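\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\vp{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\allowdisplaybreaks
\title[Optimal frame bounds in the discretization problem]{Optimal frame bounds in the discretization problem for continuous frames}
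\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which frame bounds can be guaranteed when a continuous Parseval frame of vectors of norm at most one is sampled: the bounds $A$ and $B$ are always attainable if and only if $\sqrt B-\sqrt A\geq 2$. The finite dimensional step of the proof shows that two standard deviations suffice for the discrepancy of rank one matrices, which gives the optimal constant in the signing form of the Kadison-Singer problem. Explicit bounds for scalable frames, Gabor frames, and frames of exponentials follow.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
Let $H$ be a separable real or complex Hilbert space and let $0<A\leq B$. A countable family $(v_j)_{j\in J}$ in $H$ is a {\em frame with bounds $A$ and $B$} if
$$A\|f\|^2\leq\sum_{j\in J}|\la f,v_j\ra|^2\leq B\|f\|^2\qquad\text{for all }f\in H.$$
\end{defn}

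Write $vv^*$ for the operator $f\mapsto\la f,v\ra v$. The definition says that the {\em frame operator} $S=\sum_j v_jv_j^*$ satisfies $AI\leq S\leq BI$. Many natural systems, such as the time-frequency shifts of a function, depend on a continuous parameter, and for these the sum becomes an integral.

\begin{defn}
Let $(X,\Sigma,\mu)$ be a $\sigma$-finite measure space. A measurable map $\Psi:X\to H$ is a {\em continuous frame with bounds $A$ and $B$} if
$$A\|f\|^2\leq\int_X|\la f,\Psi(t)\ra|^2\,d\mu(t)\leq B\|f\|^2\qquad\text{for all }f\in H.$$
It is {\em Bessel} if the right hand inequality holds, and then its {\em frame operator} is the weak integral $T=\int\Psi(t)\Psi(t)^*\,d\mu(t)$. For both kinds of frames, {\em tight} refers to the case $A=B$ and {\em Parseval} to the case $A=B=1$. A {\em sampling} of $\Psi$ is a countable family $(\Psi(t_j))_{j\in J}$, where the points $t_j\in X$ need not be distinct.
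\end{defn}

Ali, Antoine, and Gazeau \cite{AAG} asked which continuous frames have a sampling that is a frame. Freeman and Speegle \cite{FS} solved this discretization problem. They proved that every bounded continuous frame has such a sampling, and that for continuous Parseval frames in the unit ball the bounds of the sampling can be taken to be universal constants. Their proof, like the earlier construction of frames of exponentials by Nitzan, Olevskii, and Ulanovskii \cite{NOU}, repeatedly halves a frame by means of the theorem of Marcus, Spielman, and Srivastava \cite{MSS}. Bownik \cite{B} refined the halving method and obtained nearly tight samplings, with bounds $(1\pm\vp)a$ for some $a$ of order $\vp^{-2}$. Our main result identifies exactly which universal bounds are possible.

\begin{thm}\label{T:main}
For $0<A\leq B$ the following are equivalent.
\begin{enumerate}
\item Every continuous Parseval frame $\Psi:X\to H$ with $\|\Psi(t)\|\leq1$ for all $t\in X$ has a sampling which is a frame with bounds $A$ and $B$.
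\item Statement (1) holds whenever $X$ is finite and $H$ is real and finite dimensional.
\item $\sqrt B-\sqrt A\geq2$.
\end{enumerate}
\end{thm}

For instance, the lower bound $1$ can always be had together with the upper bound $9$, and with no smaller one. Some universal positive lower bound accompanies the upper bound $B$ exactly when $B>4$. For $0<\vp<1$, the bounds $(1\pm\vp)a$ can be guaranteed exactly when $a\geq2(1+\sqrt{1-\vp^2})/\vp^2$.

The sufficiency of (3) is the tight case of the next theorem. After rescaling the vectors and the measure it applies to every bounded continuous frame, so it contains the existence theorem of \cite{FS}.

\begin{thm}\label{T:general}
Let $\Psi:X\to H$ be a continuous frame with bounds $1<A\leq B$ such that $\|\Psi(t)\|\leq 1$ for all $t\in X$. Then $\Psi$ has a sampling which is a frame with bounds $(\sqrt A-1)^2$ and $(\sqrt B+1)^2$. If $\mu$ is non-atomic, then the sample points can be chosen distinct.
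\end{thm}

The numbers $(\sqrt r\pm1)^2$ are the edges of the Marchenko-Pastur law. Their ratio is the one achieved in finite dimensions by Batson, Spielman, and Srivastava \cite{BSS}, who are free to assign a different weight to each selected vector. Here all weights equal one. When we start from a discrete frame, repetitions can be avoided as well, which makes \cite[Corollary 1.5]{FS} explicit.

\begin{cor}\label{C:subset}
Let $A>0$. Every tight frame in the unit ball of $H$ with frame bound at least $A$ has a subfamily which is a frame with bounds $A$ and $(\sqrt A+2)^2$.
\end{cor}

We select the sample in one step, without repeated halving. This calls for a two-sided selection theorem with the best constant, which we prove as Theorem \ref{T:select}. Its symmetric case reads as follows.

\begin{thm}\label{T:two}
Let $v_1,\dots,v_m\in\C^d$, let $\xi_1,\dots,\xi_m$ be independent real random variables with finite support, and put $\sigma^2=\|\sum_i\Var(\xi_i)(v_iv_i^*)^2\|$. Then there are numbers $\vp_i$ in the support of $\xi_i$ such that
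$$\Big\|\sum_{i=1}^m(\vp_i-\E\xi_i)v_iv_i^*\Big\|\leq2\sigma.$$
\end{thm}

\begin{cor}\label{C:weaver}
If $(v_i)$ is a Parseval frame of $H$ with $\|v_i\|^2\leq\delta$ for all $i$, then there are signs $\vp_i=\pm1$ with $\|\sum_i\vp_iv_iv_i^*\|\leq2\sqrt\delta$. Thus for $\delta<1/4$ the frame can be partitioned into two frames with bounds $\frac12-\sqrt\delta$ and $\frac12+\sqrt\delta$.
\end{cor}

Kyng, Luh, and Song \cite{KLS} proved Theorem \ref{T:two} with $4\sigma$ in place of $2\sigma$, and Xie, Xu, and Zhu \cite{XXZ} obtained $3\sigma$. Corollary \ref{C:weaver} is a form of Weaver's reformulation \cite{W} of the Kadison-Singer problem. The bound in \cite{MSS} is $\sqrt{8\delta}+2\delta$, which was improved to $\sqrt{8\delta(1-2\delta)}$ for $\delta<1/4$ in \cite{BCMS}. As reported in \cite{V}, Song and Yue \cite{SY} have recently announced that the least $c$ for which the bound $c\sqrt\delta$ always holds satisfies $2\leq c\leq2.176$. Together with their lower bound, Corollary \ref{C:weaver} gives $c=2$.

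The polynomial behind our proof is an expected product of two determinants, as in \cite{KLS}, and the passage from the polynomial to a subset is a variant of the interlacing argument of \cite{MSS}. The new part is the estimate of the largest root, which replaces the barrier method. We show that the matrix gradient of the polynomial is log-concave in the sense of Nakano. This notion is taken from the matrix valued Pr\'ekopa theorem of Raufi \cite{R}, see also \cite{CE}, and we verify it by a maximum principle in the spirit of Hamilton \cite{H}. It leads to a root bound of Heilmann-Lieb type \cite{HL} in terms of the expression in Lehner's formula for norms of free operators \cite{L}. That expression also underlies the recent algorithms for the Kadison-Singer problem in \cite{EJ,K}. Our argument is not algorithmic, and it concerns frame bounds only. For separation and density of the sample points, see \cite{B,BV}.

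Section \ref{S:app} contains applications. Section \ref{S:part} contains the finite dimensional results and ends with the examples showing that condition (3) is necessary. Two measure theoretic lemmas are proved in Section \ref{S:lem}, and Section \ref{S:disc} uses them to complete the proofs of Theorems \ref{T:main} and \ref{T:general} and of Corollary \ref{C:subset}.

\section{Applications}\label{S:app}

We revisit the three applications considered in \cite{FS}. We do not claim that the bounds are best possible within the special classes of Gabor and exponential systems.

\subsection{Scalable Frames}
A countable family of unit vectors $(v_j)_{j\in J}$ is {\em scalable} if $(d_jv_j)_{j\in J}$ is a Parseval frame for some scalars $d_j$. In finite dimensions, \cite[Theorem 2.1]{FS} shows that scalars of the form $\sqrt m/N$ give frame bounds which tend to $1$ as $N\to\infty$. We obtain explicit bounds in every separable space.

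\begin{thm}
If $(v_j)_{j\in J}$ is scalable and $N>1$, then there are integers $m_j\geq0$ such that $(N^{-1}\sqrt{m_j}\,v_j)_{j\in J}$ is a frame with bounds $(1-1/N)^2$ and $(1+1/N)^2$.
\end{thm}

\begin{proof}
With $\mu(\{j\})=N^2|d_j|^2$, the map $j\mapsto v_j$ is a tight continuous frame with bound $N^2$. Let $m_j$ be the number of times that $j$ occurs in the sampling from Theorem \ref{T:general}. It is finite because the sampling has an upper frame bound.
\end{proof}

\subsection{Gabor Frames}
If $\|g\|_{L_2(\R^d)}=1$, then the unit vectors $e^{2\pi ib\cdot x}g(x-a)$ form a continuous Parseval frame with respect to Lebesgue measure on $\R^{2d}$. We multiply this measure by $r$ and apply Theorem \ref{T:general}.

\begin{cor}
For every unit vector $g\in L_2(\R^d)$ and every $r>1$ there is a countable set $\Lambda\subseteq\R^{2d}$ such that $(e^{2\pi ib\cdot x}g(x-a))_{(a,b)\in\Lambda}$ is a frame of $L_2(\R^d)$ with bounds $(\sqrt r-1)^2$ and $(\sqrt r+1)^2$.
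\end{cor}

\subsection{Frames of exponentials}
The next corollary gives explicit constants in the theorem of \cite{NOU}.

\begin{cor}
Let $\Omega\subseteq\R^d$ have finite positive measure and let $r>1$. There is a countable set $\Lambda\subseteq\R^d$ such that $(e^{2\pi i\lambda\cdot x})_{\lambda\in\Lambda}$ is a frame of $L_2(\Omega)$ with bounds $(\sqrt r-1)^2|\Omega|$ and $(\sqrt r+1)^2|\Omega|$. If $\Omega\subseteq[0,1]^d$, then the bounds $|\Omega|$ and $9|\Omega|$ can be achieved with $\Lambda\subseteq\Z^d$.
\end{cor}

\begin{proof}
By Plancherel's theorem, the unit vectors $|\Omega|^{-1/2}e^{2\pi i\lambda\cdot x}$ form a tight continuous frame with bound $r$ for the measure $r|\Omega|\,d\lambda$, so Theorem \ref{T:general} applies. If $\Omega\subseteq[0,1]^d$, then those with $\lambda\in\Z^d$ form a tight frame with bound $1/|\Omega|\geq1$, and we use Corollary \ref{C:subset} with $A=1$.
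\end{proof}

\section{Frame Partitions}\label{S:part}

In this section we prove the selection theorem, Theorem \ref{T:select}, and deduce Theorem \ref{T:two} and Corollary \ref{C:weaver}. For Hermitian matrices, $E\geq0$ means positive semidefinite and $E>0$ means positive definite.

Fix non-zero vectors $v_1,\dots,v_m\in\C^d$. We use one copy of $\C^d$ for the upper bound and another for the lower bound. Let $n=2d$ and put
$$a_i=v_i\oplus0,\qquad b_i=0\oplus v_i,\qquad U_i=a_ia_i^*,\qquad V_i=b_ib_i^*.$$
{\em Block diagonal} refers to the decomposition $\C^n=\C^d\oplus\C^d$. If $F$ is a polynomial in the entries of an $n\times n$ complex matrix $Z$, we write $\partial_EF(Z)=\frac d{ds}F(Z+sE)|_{s=0}$. For $t\in[0,\infty)^m$ define
$$L_i=\partial_{U_i}\partial_{V_i},\qquad P_t=\prod_{i=1}^m(1-t_iL_i)\det,\qquad M_t=\prod_{i=1}^m(1-t_iL_i)\adj,$$
where $\adj$ is the adjugate matrix and the operators act entrywise. Then $\partial_EP_t=\tr(EM_t)$. If $Z$ is Hermitian, then $P_t(Z)$ is real and $M_t(Z)$ is Hermitian. If $Z$ is block diagonal, then so is $M_t(Z)$, since the directions $U_i$ and $V_i$ are block diagonal. The homogeneous part of $P_t$ of highest degree is $\det$.

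Let $\cD$ be the linear span of $\det$ and its partial derivatives of all orders. For invertible $Z$,
$$\partial_E\partial_{E'}\det(Z)=\det(Z)\big(\tr(Z^{-1}E)\tr(Z^{-1}E')-\tr(Z^{-1}EZ^{-1}E')\big).$$
As derivatives commute, this gives the following identities on $\cD$:
\begin{equation}\label{E:rankone}
\partial_E^2=0\quad\text{if $E$ has rank one},\qquad\qquad\partial_{a_ib_i^*}\partial_{b_ia_i^*}=-L_i.
\end{equation}
In particular, translation by a rank one matrix $E$ acts on $\cD$ as $1+\partial_E$, and the product of $L_i$ with any of $\partial_{U_i}$, $\partial_{V_i}$, $\partial_{a_ib_i^*}$, $\partial_{b_ia_i^*}$ vanishes on $\cD$. For $\zeta\in\C$ consider the Hermitian matrix $N_i(\zeta)=\zeta a_ib_i^*+\bar\zeta b_ia_i^*$. It follows that for $F\in\cD$ and $\tau\in\R$,
\begin{equation}\label{E:disc}
\big((1-\tau L_i)F\big)(Z+N_i(\zeta))=F(Z)+\partial_{N_i(\zeta)}F(Z)-(|\zeta|^2+\tau)L_iF(Z).
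\end{equation}

Let $\cT$ be the set of matrices $Z+iY$ with $Z$ Hermitian and $Y>0$. A polynomial is {\em stable} if it has no zero in $\cT$. The next two lemmas are versions of standard facts about stable and hyperbolic polynomials \cite{LS,G}, and we give short proofs.

\begin{lem}\label{L:stable}
The polynomial $P_t$ is stable for every $t\in[0,\infty)^m$.
\end{lem}

\begin{proof}
The determinant is stable, since $\im(u^*Zu)>0$ for $Z\in\cT$ and $u\neq0$. It is enough to show that $(1-\tau L_i)F$ is stable when $F\in\cD$ is stable and $\tau>0$. Suppose that $F(Z)=\tau L_iF(Z)$ for some $Z\in\cT$. The function $\zeta\mapsto F(Z+N_i(\zeta))$ has no zero in $\C$. By \eqref{E:disc}, on the circle $|\zeta|^2=\tau$ it agrees with the real linear map $\zeta\mapsto\partial_{N_i(\zeta)}F(Z)$. This map is therefore invertible, and it has winding number $\pm1$ on the circle. This forces a zero inside the circle, a contradiction.
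\end{proof}

For Hermitian $Z$, the polynomial $s\mapsto P_t(Z+sI)$ is thus monic of degree $n$ and has only real roots. Let $\cR$ be the set of pairs $(Z,t)$, with $Z$ Hermitian and $t\in[0,\infty)^m$, for which all these roots are negative. Note that $(Z,0)\in\cR$ if and only if $Z>0$. By continuity of the roots,
\begin{equation}\label{E:region}
\begin{gathered}
\text{$\cR$ is relatively open, $P_t(Z)>0$ on $\cR$, and}\\
\text{a point of the closure of $\cR$ with $P_t(Z)\neq0$ belongs to $\cR$.}
\end{gathered}
\end{equation}

\begin{lem}\label{L:positive}
Let $(Z,t)\in\cR$ and let $E,E_1,\dots,E_k\geq0$.
\begin{enumerate}
\item We have $(Z+E,t)\in\cR$ and $P_t(Z)\leq P_t(Z+E)\leq P_t(Z)\exp(\partial_EP_t(Z)/P_t(Z))$.
\item The polynomial $\partial_{E_1}\cdots\partial_{E_k}P_t$ is either identically zero or positive at $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $E>0$. For $0\leq\theta\leq1$, the polynomial $s\mapsto P_t(Z+s((1-\theta)I+\theta E))$ has degree $n$, has only real roots, and does not vanish at $0$. Its roots are negative for $\theta=0$, hence also for $\theta=1$. Thus $P_t(Z+sE)=P_t(Z)\prod_j(1+c_js)$ with $c_j>0$, which gives both inequalities. They extend to $E\geq0$ by continuity. The first one, applied to $E+sI$ for all $s\geq0$, shows that $(Z+E,t)\in\cR$.

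(2) Fix $t$ and let $\cU=\{Z:(Z,t)\in\cR\}$. By induction it suffices to show that if $F$ is stable and positive on $\cU$, then $\partial_EF$ either is zero or has the same two properties. Let $\varphi=\partial_EF/F$. Then $\varphi(Z)=-\sum_j1/s_j$, where the $s_j$ are the roots of $s\mapsto F(Z+sE)$. If $E>0$, these roots lie in the lower half plane for $Z\in\cT$, and by stability and (1) they are real and negative for $Z\in\cU$. Hence $\im\varphi\leq0$ on $\cT$ and $\varphi\geq0$ on $\cU$. By continuity the same holds for $E\geq0$.

If $\varphi$ vanishes at a point of $\cT$, then $\varphi\equiv0$ by the open mapping theorem. If $\varphi$ vanishes at $Z\in\cU$, then $s\mapsto\varphi(Z+sI)$ vanishes at $0$ to order at least two, because it is non-negative for small real $s$. Near a zero of finite order at least two it would take values with positive imaginary part in the upper half plane. So it vanishes identically, $\varphi$ has a zero in $\cT$, and again $\varphi\equiv0$.
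\end{proof}

The polynomials $L_i\det$ and $\partial_{uu^*}\det$ for $u\neq0$ do not vanish at $I$. Hence Lemma \ref{L:positive} gives
$$L_iP_t(Z)>0\quad\text{and}\quad M_t(Z)>0\qquad\text{for all }(Z,t)\in\cR.$$
We now come to the main step. At a point of $\cR$ we write $M=M_t$ and define, for Hermitian $E$ and $E'$,
$$\Theta(E,E')=(\partial_EM)M^{-1}(\partial_{E'}M)-\partial_E\partial_{E'}M.$$

\begin{thm}\label{T:nakano}
At every point of $\cR$, for all Hermitian $E_1,\dots,E_k$ and all $y_1,\dots,y_k\in\C^n$,
$$\sum_{\alpha,\beta=1}^ky_\alpha^*\,\Theta(E_\alpha,E_\beta)\,y_\beta\geq0.$$
\end{thm}

\begin{proof}
As $\Theta$ is real bilinear, we may assume that the $E_\alpha$ form a fixed basis of the real vector space of Hermitian matrices, and that $E_\alpha=u_\alpha u_\alpha^*$. We write $\partial_\alpha=\partial_{E_\alpha}$, and we let $\Theta$ also denote the Hermitian block matrix $(\Theta(E_\alpha,E_\beta))_{\alpha,\beta}$. We prove that $\Theta\geq0$ at $(Z,t)\in\cR$ by induction on the number of non-zero coordinates of $t$.

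If $t=0$, then $M=\det(Z)G$ with $G=Z^{-1}>0$. Differentiating twice gives
$$\Theta(E,E')=\det(Z)\big(\tr(GEGE')\,G-GE'GEG\big).$$
With $\tilde u_\alpha=G^{1/2}u_\alpha$ and $\tilde y_\alpha=G^{1/2}y_\alpha$ we obtain
\begin{align*}
\frac{y^*\Theta y}{\det Z}&=\sum_{\alpha,\beta}(\tilde u_\beta^*\tilde u_\alpha)\big((\tilde y_\alpha^*\tilde y_\beta)(\tilde u_\alpha^*\tilde u_\beta)-(\tilde y_\alpha^*\tilde u_\beta)(\tilde u_\alpha^*\tilde y_\beta)\big)\\
&=\frac12\Big\|\sum_\alpha(\tilde y_\alpha\otimes\tilde u_\alpha-\tilde u_\alpha\otimes\tilde y_\alpha)\otimes\overline{\tilde u_\alpha}\Big\|^2\geq0.
\end{align*}

For the induction step, let $(Z,t)\in\cR$ with $t_i>0$. We shall place this point on a disc in $\cR$ whose boundary lies in $\{t_i=0\}$. Let $t[\tau]$ denote $t$ with its $i$th coordinate replaced by $\tau$. Put $F=P_{t[0]}$ and $\ell=L_iF(Z)=L_iP_t(Z)>0$. The function $\zeta\mapsto\partial_{N_i(\zeta)}F(Z)$ is real valued and real linear, so it equals $2\ell\re(\bar\zeta_0\zeta)$ for some $\zeta_0\in\C$. Define
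$$\tau(\zeta)=t_i+|\zeta_0|^2-|\zeta-\zeta_0|^2,\qquad\Gamma(\zeta)=\big(Z+N_i(\zeta),\,t[\tau(\zeta)]\big),$$
and let $\Delta$ be the closed disc $\{\zeta:\tau(\zeta)\geq0\}$. Then $0\in\Delta$ and $\Gamma(0)=(Z,t)$.

Since $|\zeta|^2+\tau(\zeta)=t_i+2\re(\bar\zeta_0\zeta)$, formula \eqref{E:disc} has two consequences. First, $P$ takes the constant value $P_t(Z)>0$ on $\Gamma(\Delta)$, so $\Gamma(\Delta)\subseteq\cR$ by \eqref{E:region} and connectedness. Second, every partial derivative of $P$ in the matrix variable, evaluated at $\Gamma(\zeta)$, is a real affine function of $\zeta$. This applies to the entries of $M$, $\partial_\alpha M$, and $\partial_\alpha\partial_\beta M$. Let $\Theta_\zeta$ be the value of $\Theta$ at $\Gamma(\zeta)$. It is continuous on $\Delta$, and $\Theta_\zeta\geq0$ on the boundary of $\Delta$ by the induction hypothesis.

Let $\zeta$ be an interior point of $\Delta$, and let $h\in\C$ satisfy $|h|=1$ and $\re(\bar h(\zeta-\zeta_0))=0$. Then
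\begin{equation}\label{E:tangent}
\tau(\zeta+sh)=\tau(\zeta)-s^2\qquad(s\in\R).
\end{equation}
Fix $y=(y_\alpha)$. Along the curve $s\mapsto\Gamma(\zeta+sh)$ we have $y^*\Theta y=g^*M^{-1}g-c$, where
$$M,\qquad g=\sum_\beta(\partial_\beta M)y_\beta,\qquad c=\sum_{\alpha,\beta}y_\alpha^*(\partial_\alpha\partial_\beta M)y_\beta$$
are all affine in $s$. With a dot denoting $d/ds$, it follows that
$$\frac{d^2}{ds^2}\,y^*\Theta_{\zeta+sh}\,y=2w^*M^{-1}w,\qquad\text{where }w=\dot MM^{-1}g-\dot g.$$
Write $N_i(h)=\sum_\alpha h_\alpha E_\alpha$ with $h_\alpha\in\R$. By \eqref{E:tangent} the parameter $\tau$ is stationary at $s=0$, so there the derivative $d/ds$ acts as $\sum_\alpha h_\alpha\partial_\alpha$. Hence, at $s=0$,
$$w=\sum_{\alpha,\beta}h_\alpha\big((\partial_\alpha M)M^{-1}(\partial_\beta M)-\partial_\alpha\partial_\beta M\big)y_\beta=\sum_\alpha h_\alpha(\Theta_\zeta y)_\alpha.$$
As $M^{-1}$ is bounded on $\Gamma(\Delta)$, there is a constant $C$, independent of $\zeta$, $h$, and $y$, such that
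\begin{equation}\label{E:riccati}
\frac{d^2}{ds^2}\Big|_{s=0}\,y^*\Theta_{\zeta+sh}\,y\leq C\|\Theta_\zeta y\|^2.
\end{equation}

Choose $\kappa$ with $2\kappa>C\max_\Delta\|\Theta_\zeta\|$. If some $\Theta_\zeta$ is not positive semidefinite, then the function $-e^{-\kappa\tau(\zeta)}y^*\Theta_\zeta y$ has a positive maximum over $\zeta\in\Delta$ and $\|y\|=1$. At a maximizing pair, $\zeta$ is interior and $\Theta_\zeta y=-\lambda y$ with $0<\lambda\leq\|\Theta_\zeta\|$. Take $h$ as above. By \eqref{E:tangent}, the function $s\mapsto-e^{\kappa s^2}y^*\Theta_{\zeta+sh}y$ has a local maximum at $0$. By \eqref{E:riccati}, its second derivative there is at least $2\kappa\lambda-C\lambda^2>0$. This contradiction shows that $\Theta_\zeta\geq0$ on all of $\Delta$, and in particular for $\zeta=0$.
\end{proof}

Theorem \ref{T:nakano} yields an inequality for the logarithmic gradient of $P_t$ in which no higher derivatives appear. On $\cR$ put $G_t(Z)=M_t(Z)/P_t(Z)>0$, and define the order preserving linear map
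$$\eta_t(Y)=\sum_{i=1}^mt_i\big(\tr(V_iY)\,U_i+\tr(U_iY)\,V_i\big).$$

\begin{lem}\label{L:dyson}
If $(Z,t)\in\cR$ and $Z$ is block diagonal, then $G_t(Z)^{-1}\geq Z-\eta_t(G_t(Z))$.
\end{lem}

\begin{proof}
We omit the subscript $t$. Let $(E_\alpha,C_\alpha)$ run through the $2m$ pairs $(U_i,t_iV_i)$ and $(V_i,t_iU_i)$, and write $\partial_\alpha=\partial_{E_\alpha}$. For a matrix valued polynomial $F$, put $\cL F=\sum_it_iL_iF$ and $DF=\sum_\alpha C_\alpha\partial_\alpha F$. The product rule gives $\cL(ZF)=Z\cL F+DF$. Since $D$ commutes with $\cL$, we get $e^{-\cL}(ZF)=(Z-D)e^{-\cL}F$, where the exponential series terminate. On $\cD$ we have $e^{-\cL}=\prod_i(1-t_iL_i)$. Applying $e^{-\cL}$ to the identity $Z\adj(Z)=\det(Z)I$ therefore gives the first of the following identities. For Hermitian $Z$ the second is its adjoint.
\begin{equation}\label{E:SD}
\sum_\alpha C_\alpha(\partial_\alpha M)=ZM-PI,\qquad\sum_\beta(\partial_\beta M)C_\beta=MZ-PI.
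\end{equation}
Apply $\partial_\beta$ to the first identity, multiply on the right by $C_\beta$, and sum over $\beta$. This gives
$$\sum_{\alpha,\beta}C_\alpha(\partial_\alpha\partial_\beta M)C_\beta=\sum_\beta E_\beta MC_\beta+Z(MZ-PI)-\sum_\beta(\partial_\beta P)C_\beta.$$
At our point $M$ is block diagonal, so $U_iMV_i=V_iMU_i=0$ and the first sum on the right vanishes. The last sum equals $P\eta(G)$. Theorem \ref{T:nakano} with $y_\alpha=C_\alpha y$, together with \eqref{E:SD}, now gives
\begin{align*}
0\leq\sum_{\alpha,\beta}C_\alpha\Theta(E_\alpha,E_\beta)C_\beta&=(ZM-PI)M^{-1}(MZ-PI)-Z(MZ-PI)+P\eta(G)\\
&=P\big(G^{-1}-Z+\eta(G)\big).\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{T:root}
Let $t\in[0,\infty)^m$ and $Y>0$. If $Z$ is block diagonal and $Z\geq Y^{-1}+\eta_t(Y)$, then $(Z,t)\in\cR$ and $G_t(Z)\leq Y$.
\end{thm}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_n$ be the roots of $s\mapsto P_t(Z+sI)$. Then $(Z+sI,t)\in\cR$ exactly when $s>\lambda_1$. In that case $G(s)=G_t(Z+sI)$ is positive definite, with trace $\sum_j(s-\lambda_j)^{-1}$. Let $\mathcal S$ be the set of $s\geq0$ such that $s>\lambda_1$ and $G(s)\leq Y$.

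The set $\mathcal S$ contains all large $s$. Every $s\in\mathcal S$ satisfies $s-\lambda_1\geq1/\tr Y$, so $\mathcal S$ is closed. If $s\in\mathcal S$ and $s>0$, then Lemma \ref{L:dyson} gives
$$G(s)^{-1}\geq Z+sI-\eta_t(Y)\geq Y^{-1}+sI.$$
Thus $G(s)<Y$, and $\mathcal S$ contains a neighborhood of $s$. It follows that $\mathcal S=[0,\infty)$.
\end{proof}

We can now prove the selection theorem. We make the subset random and bound its correlations in \eqref{E:corr}, because this is what preserves the lower frame bound in the passage to infinite dimensions. The distribution is a discrete analogue of a Doob transform.

\begin{thm}\label{T:select}
Let $v_1,\dots,v_m\in H$, let $x\in[0,1]^m$, and let $p,q>0$. Put
$$T=\sum_{i=1}^mx_iv_iv_i^*,\qquad W=\sum_{i=1}^mx_i(1-x_i)\|v_i\|^2v_iv_i^*.$$
There is a random set $J\subseteq\{1,\dots,m\}$ which always satisfies
\begin{equation}\label{E:select}
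T-q^{-1}I-pW\leq\sum_{i\in J}v_iv_i^*\leq T+p^{-1}I+qW,
\end{equation}
and such that for every $K\subseteq\{1,\dots,m\}$,
\begin{equation}\label{E:corr}
\mathbb P(K\subseteq J)\leq\prod_{i\in K}x_i\,e^{(p+q)\|v_i\|^2}.
\end{equation}
\end{thm}

\begin{proof}
We never select zero vectors. By restricting to the span of the others, and complexifying if necessary, we may assume that the $v_i$ are non-zero vectors in $\C^d$. Let $S_-$ and $S_+$ be the left and right hand sides of \eqref{E:select}. For $z\in[0,1]^m$ put
$$Z(z)=\Big(S_+-\sum_iz_iv_iv_i^*\Big)\oplus\Big(\sum_iz_iv_iv_i^*-S_-\Big),\qquad t_i(z)=z_i(1-z_i),$$
and call $z$ {\em good} if $(Z(z),t(z))\in\cR$. For $Y=pI\oplus qI$ we have $\eta_{t(x)}(Y)=qW\oplus pW$, so that $Z(x)=Y^{-1}+\eta_{t(x)}(Y)$. By Theorem \ref{T:root}, the point $x$ is good and $G_{t(x)}(Z(x))\leq Y$.

Let $\xi=(\xi_i)$ have independent coordinates in $\{0,1\}$ with $\E\xi_i=z_i$, and define
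$$Q_K(z)=\E\Big[\prod_{i\in K}\xi_i\cdot\det\Big(Z(\xi)+\sum_{i\in K}U_i\Big)\Big].$$
This function is affine in each $z_i$. We have $Z(\xi)=Z(z)+\sum_i(\xi_i-z_i)(V_i-U_i)$. By \eqref{E:rankone} and independence, $Q_K(z)$ is obtained by applying to $\det$ one differential operator for each $i$ and evaluating at $Z(z)$. Write $t=t(z)$. For $i\notin K$ the operator is
$$\E\big[(1-(\xi_i-z_i)\partial_{U_i})(1+(\xi_i-z_i)\partial_{V_i})\big]=1-t_iL_i.$$
For $i\in K$ it is $z_i(1+z_i\partial_{U_i})(1+(1-z_i)\partial_{V_i})$, which on $\cD$ equals
$$z_i\big(1+z_i\partial_{U_i}+(1-z_i)\partial_{V_i}+2t_iL_i\big)(1-t_iL_i).$$
Consequently,
$$Q_K(z)=\Big(\prod_{i\in K}z_i\big(1+z_i\partial_{U_i}+(1-z_i)\partial_{V_i}+2t_iL_i\big)P_t\Big)(Z(z)).$$
In particular $Q_\emptyset(z)=P_t(Z(z))$. By Lemma \ref{L:positive}(2), $Q_K\geq0$ at good points. At such points the expression can only increase if the inner coefficients $z_i$, $1-z_i$, and $2t_i$ are replaced by $1$. Using Lemma \ref{L:positive}(1) and $G_{t(x)}(Z(x))\leq Y$, we get
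\begin{equation}\label{E:QK}
Q_K(x)\leq\prod_{i\in K}x_i\cdot P_{t(x)}\Big(Z(x)+\sum_{i\in K}(U_i+V_i)\Big)\leq Q_\emptyset(x)\prod_{i\in K}x_i\,e^{(p+q)\|v_i\|^2}.
\end{equation}

Next we show that for every good $z$ there is a probability measure $\pi_z$ on the good points of $\{0,1\}^m$ such that
\begin{equation}\label{E:doob}
\int\frac{Q_K}{Q_\emptyset}\,d\pi_z\leq\frac{Q_K(z)}{Q_\emptyset(z)}\qquad\text{for all }K.
\end{equation}
We use induction on the number of coordinates of $z$ in $(0,1)$. If there are none, take the point mass at $z$. Otherwise let $0<z_i<1$, and consider the segment obtained by letting the $i$th coordinate of $z$ range over $[0,1]$. Its good points form a relatively open set. Let $z'$ and $z''$ be the endpoints of the component containing $z$, and write $z=\theta z'+(1-\theta)z''$. All the $Q_K$ are non-negative at $z'$ and $z''$. If $Q_\emptyset$ is positive at one of these points, then by \eqref{E:region} that point is good. It must then be an end of the segment, and the induction hypothesis applies to it. Put
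$$\pi_z=\frac{\theta Q_\emptyset(z')}{Q_\emptyset(z)}\,\pi_{z'}+\frac{(1-\theta)Q_\emptyset(z'')}{Q_\emptyset(z)}\,\pi_{z''},$$
omitting any term with coefficient zero. Since each $Q_K$ is affine on the segment, this is a probability measure which satisfies \eqref{E:doob}.

Let $J$ be the random set whose indicator $1_J$ has distribution $\pi_x$. As $1_J$ is good and $t(1_J)=0$, we have $Z(1_J)>0$, which gives \eqref{E:select}. It also shows that $Q_K(1_J)\geq Q_\emptyset(1_J)$ when $K\subseteq J$. Thus \eqref{E:corr} follows from \eqref{E:doob} and \eqref{E:QK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
We may assume that $\sigma>0$. If $\E\xi_i$ lies in the support of $\xi_i$, we take $\vp_i=\E\xi_i$ and discard the index $i$. For the other indices, let $\alpha_i<\E\xi_i<\beta_i$ be the nearest points of the support, and write $\E\xi_i=\alpha_i+x_i(\beta_i-\alpha_i)$. Taking expectations in $(\xi_i-\alpha_i)(\xi_i-\beta_i)\geq0$ gives $\Var(\xi_i)\geq(\beta_i-\alpha_i)^2x_i(1-x_i)$. Apply Theorem \ref{T:select} to the vectors $\sqrt{\beta_i-\alpha_i}\,v_i$ with $p=q=1/\sigma$. Then $W\leq\sigma^2I$. By \eqref{E:select} we may take $\vp_i=\beta_i$ for $i\in J$ and $\vp_i=\alpha_i$ for $i\notin J$.
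\end{proof}

\begin{proof}[Proof of Corollary \ref{C:weaver}]
Apply Theorem \ref{T:two} to the first $m$ vectors, with uniformly distributed signs $\xi_i$. As $\sigma^2\leq\delta$, there are signs $\vp_i^{(m)}$ with
$$\Big|\sum_{i\leq m}\vp_i^{(m)}|\la f,v_i\ra|^2\Big|\leq2\sqrt\delta\,\|f\|^2\qquad\text{for all }f\in H.$$
If the frame is infinite, pass to a subsequence along which each sign is eventually constant and use dominated convergence. The two sign classes have frame operators $\frac12(I\pm\sum_i\vp_iv_iv_i^*)$.
\end{proof}

We close the section by showing that the condition $\sqrt B-\sqrt A\geq2$ cannot be weakened. As in the Alon-Boppana bound for graphs \cite{N}, the obstruction comes from trees.

\begin{thm}\label{T:sharp}
Let $0<A\leq B$ with $\sqrt B-\sqrt A<2$. There is a continuous Parseval frame, indexed by a finite set and contained in the unit ball of a finite dimensional real Hilbert space, which has no sampling with frame bounds $A$ and $B$.
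\end{thm}

\begin{proof}
Choose $0<a<A$, $b>B$, and $0<\gamma<1$ such that
$$\rho=\frac{4\gamma-(\sqrt b-\sqrt a)^2}{b}>0,$$
and let $\theta_k=1+k\rho$. Let $\cF$ be a finite family of unit vectors in a finite dimensional real Hilbert space. We say that $\cF$ is {\em $\vp$-scalable} if $\|\sum_{v\in\cF}c_vvv^*-I\|\leq\vp$ for some weights $c_v>0$. An operator $S=\sum_{v\in\cF}n_vvv^*$ with integers $n_v\geq0$ is {\em admissible} if $aI<S<bI$.

We construct by induction on $k\geq0$, for every $\vp>0$, an $\vp$-scalable family $\cF$ and a unit vector $e$ such that every admissible $S$ satisfies
\begin{equation}\label{E:tree}
1+\gamma\psi\geq\theta_k(1-\gamma\phi),\qquad\text{where }\phi=e^*(bI-S)^{-1}e,\quad\psi=e^*(S-aI)^{-1}e.
\end{equation}
For $k=0$ the inequality is automatic, and we take $\cF=\{e\}$ in a one dimensional space.

Suppose that $\cF$ and $e$ have been constructed for $k$ and $\vp/2$. Take mutually orthogonal copies $(H_j,\cF_j,e_j)$, $1\leq j\leq D$, and a further unit vector $e'$ orthogonal to all of them. In $\R e'\oplus H_1\oplus\dots\oplus H_D$, let $\cF'$ consist of the families $\cF_j$ and the unit vectors
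$$w_j=\sqrt{1-\gamma}\,e'+\sqrt\gamma\,e_j,\qquad1\leq j\leq D.$$
The operator $\frac1{D(1-\gamma)}\sum_jw_jw_j^*$ differs from $e'e'^*$ by $O(D^{-1/2})$ in norm. So $\cF'$ is $\vp$-scalable when $D$ is large.

Let $S'=\sum_j(S_j+n_jw_jw_j^*)$ be admissible for $\cF'$, where $S_j$ is the contribution of $\cF_j$. Define $\phi'$ and $\psi'$ from $S'$ and $e'$ as in \eqref{E:tree}. Recall that $(e^*R^{-1}e)^{-1}=\min\{u^*Ru:e^*u=1\}$ for $R>0$. On $H_j$ we have $bI-S_j-\gamma n_je_je_j^*>0$. Thus $\phi_j=e_j^*(bI-S_j)^{-1}e_j$ is positive and satisfies $\gamma n_j\phi_j<1$, and
\begin{align*}
b-\frac1{\phi'}&=\sum_j\max_{u\in H_j}\Big(n_j\big(\sqrt{1-\gamma}+\sqrt\gamma\,e_j^*u\big)^2-u^*(bI-S_j)u\Big)=\sum_j\frac{(1-\gamma)n_j}{1-\gamma n_j\phi_j},\\
a+\frac1{\psi'}&=\sum_j\min_{u\in H_j}\Big(n_j\big(\sqrt{1-\gamma}+\sqrt\gamma\,e_j^*u\big)^2+u^*(S_j-aI)u\Big).
\end{align*}
If $S_j>aI$ on $H_j$, then $S_j$ is admissible for $\cF_j$. In this case the $j$th minimum equals $(1-\gamma)n_j/(1+\gamma n_j\psi_j)$, where $\psi_j=e_j^*(S_j-aI)^{-1}e_j$. Either $n_j=0$, or $n_j\geq1$ and \eqref{E:tree} gives $1+\gamma n_j\psi_j\geq\theta_k(1-\gamma n_j\phi_j)$. If $S_j>aI$ fails, then $u^*(S_j-aI)u\leq0$ for some non-zero $u\in H_j$. Since $S'>aI$ we must have $e_j^*u\neq0$, and a suitable multiple of $u$ shows that the $j$th minimum is at most $0$.

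Writing $\theta=\theta_k$ and comparing the two sums term by term, we obtain
\begin{equation}\label{E:step}
\frac1{\phi'}+\frac\theta{\psi'}\leq b-\theta a.
\end{equation}
By the arithmetic-geometric mean inequality, $(\theta\phi'+\psi')(1/\phi'+\theta/\psi')\geq4\theta$ and
$$(\theta-1)(b-\theta a)=\theta(a+b-\theta a-b/\theta)\leq\theta(\sqrt b-\sqrt a)^2=4\gamma\theta-\theta b\rho.$$
Therefore
$$\gamma(\theta_{k+1}\phi'+\psi')\geq\gamma(\theta\phi'+\psi')\geq\frac{4\gamma\theta}{b-\theta a}\geq\theta-1+\frac{\theta b\rho}{b-\theta a}\geq\theta_{k+1}-1.$$
This is \eqref{E:tree} for $k+1$, and the induction is complete.

When $\theta_k\geq b/a$, inequality \eqref{E:step} is impossible. Hence for every $\vp>0$ there is an $\vp$-scalable family $\cF$ with no admissible operator. Take $\vp\in(0,1)$ with $B(1+\vp)/(1-\vp)<b$, and let $T=\sum_vc_vvv^*$. The map $\Psi(v)=\sqrt{1-\vp}\,T^{-1/2}v$ on $\cF$ takes values in the unit ball, and it is a continuous Parseval frame for the measure $\mu(\{v\})=c_v/(1-\vp)$. A sampling with bounds $A$ and $B$ would use each $v$ a finite number $n_v$ of times, and we would have
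$$aI<\frac A{1-\vp}\,T\leq\sum_vn_vvv^*\leq\frac B{1-\vp}\,T<bI.$$
This would be an admissible operator, so no such sampling exists.
\end{proof}

\section{Lemmas}\label{S:lem}

Two lemmas take us from finitely many vectors to a general measure space without any loss in the bounds. The first is an approximate version of Theorem \ref{T:select} for finite measures.

\begin{lem}\label{L:approx}
Suppose that $\mu(X)<\infty$, and let $\Psi:X\to H$ be measurable with $\|\Psi(t)\|\leq1$ for all $t$ and with frame operator $T$. Let $p,q,\vp>0$ and $C=e^{p+q}$. There are a random finite family $(t_i)_{i\in J}$ in $X$ and a random variable $R\geq0$ with $\E R\leq\vp$ such that
\begin{equation}\label{E:approx}
(1-p)T-(q^{-1}+R)I\leq\sum_{i\in J}\Psi(t_i)\Psi(t_i)^*\leq(1+q)T+(p^{-1}+R)I,
\end{equation}
and such that for all $j\geq1$ and all measurable $\phi:X^j\to[0,\infty)$,
\begin{equation}\label{E:moment}
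\E\sum_{\substack{i_1,\dots,i_j\in J\\ \text{distinct}}}\phi(t_{i_1},\dots,t_{i_j})\leq C^j\int_{X^j}\phi\,d\mu^{\otimes j}.
\end{equation}
If $X$ is finite and each singleton is measurable with measure at most $1$, then the points $t_i$ can be taken distinct.
\end{lem}

\begin{proof}
Let $\delta>0$. As $H$ is separable, $X$ has a countable measurable partition into sets whose images under $\Psi$ have diameter at most $\delta$. Keep finitely many of these sets, each of positive measure, so that the rest have total measure at most $\delta$. Form a list $X_1,\dots,X_m$ in which each kept set $E$ appears $\lceil\mu(E)\rceil$ times. Put $x_i=\mu(X_i)/\lceil\mu(X_i)\rceil\leq1$, choose $v_i\in\Psi(X_i)$, and let $\nu_i$ be the normalized restriction of $\mu$ to $X_i$. Then $\sum_ix_i\nu_i\leq\mu$, and $T_0=\sum_ix_iv_iv_i^*$ satisfies $\|T-T_0\|\leq\delta+2\delta\mu(X)$.

Let $J$ be the random set from Theorem \ref{T:select}. Let $t_i\in X_i$ have distribution $\nu_i$, with $J,t_1,\dots,t_m$ independent. By \eqref{E:corr}, the left hand side of \eqref{E:moment} is at most
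$$C^j\sum_{i_1,\dots,i_j}x_{i_1}\cdots x_{i_j}\int\phi\,d(\nu_{i_1}\otimes\dots\otimes\nu_{i_j})\leq C^j\int\phi\,d\mu^{\otimes j}.$$
Since $W\leq T_0$, inequality \eqref{E:select} places $\sum_{i\in J}v_iv_i^*$ between $(1-p)T_0-q^{-1}I$ and $(1+q)T_0+p^{-1}I$. Replacing each $v_i$ by $\Psi(t_i)$ changes this sum by at most $2\delta|J|$ in norm. Thus \eqref{E:approx} holds with
$$R=2\delta|J|+(1+p+q)\|T-T_0\|.$$
As $\E|J|\leq C\mu(X)$, we have $\E R\leq\vp$ for small $\delta$. For the last assertion use the partition into singletons, each of which is listed at most once.
\end{proof}

The second lemma provides limits of random samples when $X$ carries no topology.

\begin{lem}\label{L:compact}
Let $(Y_k,\lambda_k)$, $k\in\N$, be finite measure spaces, and let $(\pi_N)_{N\in\N}$ be probability measures on $Y=\prod_kY_k$. Suppose that for all $k$ and $N$, the marginal of $\pi_N$ on $Y_1\times\dots\times Y_k$ is at most $\lambda_1\otimes\dots\otimes\lambda_k$. Then there are a probability measure $\pi$ on $Y$ and a subsequence along which $\int\phi\,d\pi_N\to\int\phi\,d\pi$ for every bounded measurable $\phi$ which depends on finitely many coordinates.
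\end{lem}

\begin{proof}
The $k$th marginals have densities with values in $[0,1]$. By a diagonal argument there is a subsequence along which, for every $k$, these densities converge weakly in $L_2(\lambda_1\otimes\dots\otimes\lambda_k)$. The limit $\rho_k$ is a probability density with values in $[0,1]$. Testing against functions of the first $k$ coordinates shows that $\int\rho_{k+1}(y,\cdot)\,d\lambda_{k+1}=\rho_k(y)$ for almost every $y$.

Define a probability kernel from $Y_1\times\dots\times Y_k$ to $Y_{k+1}$ by normalizing the measure $\rho_{k+1}(y,\cdot)\lambda_{k+1}$ when it is non-zero, and by normalizing $\lambda_{k+1}$ otherwise. The Ionescu-Tulcea theorem \cite[Theorem 6.17]{Ka} states that, on arbitrary measurable spaces, an initial distribution and such a sequence of kernels determine a probability measure on the infinite product with the corresponding finite marginals. Starting from $\rho_1\lambda_1$, we obtain a measure $\pi$ whose marginals have the densities $\rho_k$.
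\end{proof}

\section{Continuous frames and the discretization problem}\label{S:disc}

Our remaining results follow from the next theorem, which compares the frame operator of a sampling with that of an arbitrary Bessel map in the unit ball. The two bounds are proved as separate claims, whose proofs are closed by $\blacksquare$.

\begin{thm}\label{T:operator}
Let $\Psi:X\to H$ be Bessel with frame operator $T$, and suppose that $\|\Psi(t)\|\leq1$ for all $t\in X$. For all $p,q>0$ there is a sampling of $\Psi$, possibly empty, whose frame operator $S$ satisfies
\begin{equation}\label{E:operator}
(1-p)T-q^{-1}I\leq S\leq(1+q)T+p^{-1}I.
\end{equation}
The sample points can be chosen distinct if $\mu$ is non-atomic, and also if $X$ is countable and each singleton is measurable with measure at most $1$.
\end{thm}

\begin{proof}
Partition $X$ into measurable sets $X_1,X_2,\dots$ of finite measure, some of which may be empty. In the countable case of the statement, take these sets finite. Let $C=e^{p+q}$. Let $Y_k=\bigsqcup_{j\geq0}X_k^j$ be the space of finite tuples from $X_k$, with the finite measure $\lambda_k$ which equals $C^j\mu^{\otimes j}/j!$ on $X_k^j$. The empty tuple has mass $1$. A point $y=(y_k)$ of $Y=\prod_kY_k$ describes a sampling of $\Psi$. We write $S_k(y)$ for the sum of $\Psi(t)\Psi(t)^*$ over the entries $t$ of $y_1,\dots,y_k$.

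For $N\in\N$, apply Lemma \ref{L:approx} on $X_1\cup\dots\cup X_N$ with $\vp=1/N$, and call the error term $R_N$. Independently for each $k$, list the sample points which lie in $X_k$ in uniformly random order to get $y_k\in Y_k$. Let $\pi_N$ be the distribution of $(y_k)_{k\in\N}$.

Let $F\subseteq X_1^{j_1}\times\dots\times X_k^{j_k}$ be measurable. Given the sample, the probability that $(y_1,\dots,y_k)\in F$ is at most the number of tuples of distinct indices whose points form an element of $F$, divided by $j_1!\cdots j_k!$. By \eqref{E:moment}, the unconditional probability is at most $(\lambda_1\otimes\dots\otimes\lambda_k)(F)$. Hence Lemma \ref{L:compact} applies. Let $\pi$ be the limit measure. Limits in $N$ are taken along the corresponding subsequence.

Fix a unit vector $f\in H$. Put $u_k(y)=\la S_k(y)f,f\ra$ and $u=\sup_ku_k$, and let
$$\alpha=(1-p)\la Tf,f\ra-q^{-1},\qquad\beta=(1+q)\la Tf,f\ra+p^{-1}.$$

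\renewcommand{\qedsymbol}{$\blacksquare$}
\begin{claim}\label{C:upper}
We have $u\leq\beta$ almost surely with respect to $\pi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{C:upper}]
The frame operator of a restriction of $\Psi$ is at most $T$. By \eqref{E:approx}, the $N$th random sample therefore satisfies $u_k\leq\beta+R_N$ for all $k$. Hence $\int\min\{1,(u_k-\beta)_+\}\,d\pi_N\leq1/N$. Letting $N\to\infty$, we see that $u_k\leq\beta$ holds $\pi$-almost surely for each $k$.
\end{proof}

\begin{claim}\label{C:lower}
We have $u\geq\alpha$ almost surely with respect to $\pi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{C:lower}]
Let $r_k=\sum_{l>k}\int_{X_l}|\la f,\Psi(t)\ra|^2\,d\mu(t)$. Then $r_k\to0$ because $\Psi$ is Bessel. By \eqref{E:approx}, the $N$th random sample satisfies
$$u_N\geq\alpha-(1-p)r_N-R_N\geq\alpha-r_N-R_N.$$
For $N\geq k$, the case $j=1$ of \eqref{E:moment} gives $\int(u_N-u_k)\,d\pi_N\leq Cr_k$. Therefore
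$$\int(\alpha-u_k)_+\,d\pi_N\leq r_N+\frac1N+Cr_k.$$
The integrand is bounded and depends on only $k$ coordinates. Letting $N\to\infty$ gives
$$\int(\alpha-u)_+\,d\pi\leq\int(\alpha-u_k)_+\,d\pi\leq Cr_k,$$
and the claim follows by letting $k\to\infty$.
\end{proof}
\renewcommand{\qedsymbol}{$\square$}

For $\pi$-almost every $y$, both claims hold for all $f$ in a countable dense subset of the unit sphere. For such $y$, each $S_k(y)$ satisfies the upper bound in \eqref{E:operator} by continuity. Hence the operators $S_k(y)$ increase to a bounded operator $S$ with the same bound. The lower bound for $S$ then also extends from the dense set by continuity. So $\pi$-almost every sampling satisfies \eqref{E:operator}.

If $\mu$ is non-atomic, then $X_k$ has finite partitions into sets of arbitrarily small measure, so the diagonal of $X_k^2$ is contained in a $\mu^{\otimes2}$-null set. Thus the tuples in $Y_k$ with a repeated entry lie in a measurable set which has probability zero under every $\pi_N$. In the countable case the same is true by the last assertion of Lemma \ref{L:approx}. In both cases this set also has probability zero under $\pi$, so the sample points are almost surely distinct.
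\end{proof}

It remains to choose $p$, $q$, and the normalization of the measure.

\begin{proof}[Proof of Theorem \ref{T:general}]
Let $T$ be the frame operator of $\Psi$, and put $p=1/(\sqrt B+1)$ and $q=1/(\sqrt A-1)$. Apply Theorem \ref{T:operator} with $\mu$ replaced by $\mu/((1-p)(1+q))$. The resulting frame operator satisfies
\begin{align*}
S&\geq\frac T{1+q}-\frac1qI\geq\big(\sqrt A(\sqrt A-1)-(\sqrt A-1)\big)I=(\sqrt A-1)^2I,\\
S&\leq\frac T{1-p}+\frac1pI\leq\big(\sqrt B(\sqrt B+1)+(\sqrt B+1)\big)I=(\sqrt B+1)^2I.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:subset}]
Let $K\geq A$ be the frame bound and let $B=(\sqrt A+2)^2$. If $K\leq B$, take the whole frame. Otherwise give each index the mass $\sqrt{AB}/K\leq1$, so that $T=\sqrt{AB}\,I$. Theorem \ref{T:operator}, with $p=1/\sqrt B$ and $q=1/\sqrt A$, gives a subfamily without repetitions. Its lower bound is $\sqrt{AB}-2\sqrt A=A$, and its upper bound is $\sqrt{AB}+2\sqrt B=B$.
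\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{T:sharp}. Assume (3), and let $r=(\sqrt A+1)^2>1$. A continuous Parseval frame for $\mu$ is a tight continuous frame with bound $r$ for the measure $r\mu$. By Theorem \ref{T:general} it has a sampling with lower frame bound $(\sqrt r-1)^2=A$ and upper frame bound $(\sqrt r+1)^2=(\sqrt A+2)^2\leq B$. This proves (1).
\end{proof}

\end{document}
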